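\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^{1}}
\newcommand{\A}{\mathbb{A}^{1}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Dre}{\Delta_{\mathrm{re}}}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\dt}{dt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\idx}{idx}
\DeclareMathOperator{\FT}{FT}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\begin{frontmatter}
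\title{Wildly ramified local systems on $\mathbb{P}^{1}$ and Katz's algorithm in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider irreducible $\ell$-adic local systems on open subsets of the projective line in characteristic $p>0$, with no condition on $p$, on the rank or on the wild ramification. We prove that every rigid one is obtained from a local system of rank one by Fourier transforms, rank one twists and M\"obius transformations. We also decide which local monodromies belong to rigid local systems, and we bound the rank to which a non-rigid local system can be reduced. The proofs use a lattice of local data, on which the Fourier transform is an isometry, and an inequality of Bushnell and Henniart.
\end{abstract}
\end{frontmatter}

\section*{Introduction}
Let $\psi$ be a nontrivial additive character of a finite field $\mathbb{F}_{q}$ of characteristic $p$. If $f$ is the trace function of an $\ell$-adic sheaf on the affine line, then its Fourier transform
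\[
\hat f(y)=-\sum_{t\in\mathbb{F}_{q}}f(t)\psi(ty)
\]
is again a trace function, in general of a different rank. For example, the rank one functions $\psi(t^{3})$ and $\psi(1/t)$ give the Airy and Kloosterman sums, of rank two. We may multiply the result by a trace function of rank one, change the variable by a M\"obius transformation, and transform again. Every irreducible local system $\cE$ produced in this way from rank one is \emph{rigid}, that is,
\[
H^{1}(\PP,j_{*}\mathcal{E}nd\,\cE)=0,
\]
where $j$ is the inclusion of an open set on which $\cE$ is lisse. One is led to ask whether all rigid local systems arise in this way.

In \cite{K4}, N.~Katz gives an affirmative answer for tamely ramified local systems. His algorithm lowers the rank by the middle convolution, which is the $\ell$-adic Euler transform. In \cite{A}, D.~Arinkin adds the Fourier transform to the algorithm and settles the corresponding question of Katz for irregular connections in characteristic zero. He reports that this extension also appears in a letter of P.~Deligne. For wildly ramified $\ell$-adic local systems the extended algorithm is known to work when $p$ is large compared with the rank; see \cite{A} and the formulation used by K.~Jakob \cite{J}. The restriction has a local origin. Arinkin's estimates count cancellations between leading terms of Puiseux series. When $p$ is small, an irreducible representation of the inertia group need not be induced from a character, and it has no such description. To our knowledge the question has remained open in this case.

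In another direction, K.~Hiroe \cite{H} studies differential operators with unramified irregular singular points through a lattice of spectral types. He follows the work of W.~Crawley-Boevey \cite{C} and T.~Oshima \cite{O} on Fuchsian equations. Each choice $\jj$ of one local exponent at every singular point defines a twisted Euler transform. This transform acts on the lattice as a reflection and changes the rank by an explicit number $d(\mathbf{a};\jj)$. Under a genericity assumption, the spectral type of an irreducible operator is then a root.

In this paper we use a similar language in characteristic $p$, allowing arbitrary representations of the inertia groups. We construct a lattice of local data on which the Fourier transform is an isometry. We define numbers $d(\alpha;\jj)$ for all choices $\jj$ of irreducible local constituents, and the index of rigidity is a negative multiple of their weighted average. If the chosen constituents are characters, then $d(\alpha;\jj)$ is the change of rank under a twisted Euler transform, as in \cite{H}. Otherwise a negative value of $d(\alpha;\jj)$ forces a twisted Fourier transform to lower the rank. This division into two cases is Arinkin's. The new point is that the second case can be treated for every $p$. In place of Puiseux series we use a lower bound for the Swan conductor of a tensor product, which C.~Bushnell and G.~Henniart \cite{BH} obtained from the local Langlands correspondence.

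Our main result is that, over any algebraically closed field of characteristic $p>0$, \emph{an irreducible $\ell$-adic local system is rigid if and only if it can be reduced to rank one by Fourier transforms, rank one twists and M\"obius transformations} (Theorem~\ref{main}). There is no hypothesis on $p$, on the rank or on the local monodromy. We deduce a necessary and sufficient condition, and a finite test, for given representations of the inertia groups to be the local monodromies of a rigid local system (Theorem~\ref{existence}). This solves the rigid case of the Deligne--Simpson problem with arbitrary wild ramification.

The method also applies when $H^{1}(\PP,j_{*}\mathcal{E}nd\,\cE)$ has dimension $2g>0$. For $g\ge 2$ the rank can be reduced to at most $6g$. For $g=1$ one reaches a multiple of one of the types familiar from the Painlev\'e equations (Theorem~\ref{nonrigid}). In characteristic zero, the bound $6g$ for Fuchsian equations is due to Oshima \cite{O}, finiteness for unramified irregular singular points is due to Hiroe and Oshima \cite{HO}, and the case $g=1$ is discussed in \cite{A}. We do not decide which local data are realized when $g\ge 1$.

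\section{Local structures of $\ell$-adic sheaves}
In this section we work at a single point. The aim is Proposition~\ref{key}.

\subsection{Basic notation}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\ell\neq p$ be a prime. Put $K=k((t))$ and $I=\mathrm{Gal}(K^{\mathrm{sep}}/K)$. Let $P\subset I$ be the wild inertia group, and let $I^{s}\supset I^{s+}$ be the ramification groups in the upper numbering. Representations are continuous and finite dimensional over $\Ql$.

We recall some standard facts (see \cite[Chapter 1]{K2} and \cite[\S3.1]{K4}). The group $P$ acts on a representation $V$ through a finite quotient. The representation $V$ has $\dim V$ slopes, and their sum $\Sw V$ is an integer. An irreducible $\rho$ has a single slope $\varsigma(\rho)$, and $\rho$ is a character if $\varsigma(\rho)=0$. If $\rho$ and $\sigma$ are irreducible with different slopes, then all slopes of $\rho\otimes\sigma$ equal the larger one. We put
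\begin{gather*}
a(V)=\Sw V+\dim V-\dim V^{I},\qquad \dt V=\Sw V+\dim V,\\
\sw(V,W)=\Sw(V^{\vee}\otimes W),\qquad h(V,W)=\dim\Hom_{I}(V,W),\\
a(V,W)=a(V^{\vee}\otimes W)=\sw(V,W)+\dim V\dim W-h(V,W).
\end{gather*}
We also need the integer
\[
\theta(V)=\sum_{\mu}\max\{\mu-1,0\},
\]
where $\mu$ runs over the slopes of $V$ with multiplicities.

The indecomposable representations are the $\rho\otimes U_{m}$, where $\rho$ is irreducible and $U_{m}$ is the tame unipotent Jordan block of size $m$. The number $h(\rho\otimes U_{m},\sigma\otimes U_{m'})$ is $\min\{m,m'\}$ if $\rho\cong\sigma$, and is $0$ otherwise.

A character $\chi$ of $I$ is uniquely the product of a character of $p$-power order and a tame character $\tau(\chi)$. We view $\tau(\chi)$ as a character of $I/P=\varprojlim\mu_{N}(k)$, so that tame characters at different points of a curve can be multiplied.

\begin{thm}[Katz--Gabber {\cite[1.4.1, 1.5.6]{K1}}]\label{KG}
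Every finite Galois extension of $K$ is the completion of a Galois covering of $\PP$ with the same group, which is totally ramified over $0$, tame over $\infty$ and \'etale elsewhere. Every representation of $I$ is the monodromy at $0$ of a lisse sheaf on $\mathbb{G}_{m}$ which is tame at $\infty$.
\end{thm}

\subsection{Twists by characters}
The next lemma is known to experts; for slopes prime to $p$ compare \cite[8.5.7]{K2}. We give a proof because slopes divisible by $p$ are needed.

\begin{lem}\label{twist}
If $\rho$ is irreducible and $\dim\rho\ge2$, then $\varsigma(\rho\otimes\chi)\notin\Z$ for some character $\chi$ of $I$.
\end{lem}
\begin{proof}
Let $s\ge1$ be an integer. We first show that every character of $I^{s}/I^{s+}$ extends to $I$.

Let $L/K$ be a finite Galois extension with group $G$, and let $r=\psi_{L/K}(s)$ be the value of its Herbrand function. By \cite[V, \S6]{S} there is an exact sequence
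\[
0\longrightarrow G^{s}/G^{s+}\longrightarrow U_{L}^{r}/U_{L}^{r+1}\longrightarrow U_{K}^{s}/U_{K}^{s+1}\longrightarrow0 .
\]
The first map is $\gamma\mapsto\gamma(\pi_{L})/\pi_{L}$, for a uniformizer $\pi_L$. The second is the norm, and it is given by a nonzero additive polynomial. These sequences are compatible with the norm maps as $L$ grows.

Thus, up to a purely inseparable map, $G^{s}/G^{s+}$ is the kernel of an \'etale isogeny from $\mathbb{G}_{a}$ to the additive group $U_{K}^{s}/U_{K}^{s+1}=\{1+zt^{s}\}$. Pushing out by a character $\varphi\colon I^{s}/I^{s+}\to\Z/p\Z$ gives a covering $y^{p}-y=cz$ with a unique $c\in k$. The homomorphism $\varphi\mapsto c$ is injective because the source of the isogeny is connected.

For $\lambda\in k^{\times}$, extend the automorphism $t\mapsto\lambda t$ of $K$ to $K^{\mathrm{sep}}$. It acts on the characters $\varphi$ and multiplies $c$ by $\lambda^{\pm s}$. Hence these automorphisms permute the nontrivial $\varphi$ transitively. They preserve the property of extending to $I$, so it is enough to find one character of $I$ of slope exactly $s$. If $s=p^{m}s'$ with $p\nmid s'$, the Artin--Schreier--Witt character of the Witt vector $(t^{-s'},0,\ldots,0)$ of length $m+1$ has this slope \cite{B}. This proves the claim.

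Now choose $\chi$ so that $s=\varsigma(\rho\otimes\chi)$ is as small as possible. We have $s>0$ since $\dim\rho\ge2$. Suppose that $s\in\Z$. Take a character of the abelian group $I^{s}/I^{s+}$ occurring in $\rho\otimes\chi$, and extend it to a character $\chi'$ of $I$. The irreducible representation $\rho\otimes\chi\chi'^{-1}$ has a nonzero vector fixed by the normal subgroup $I^{s}$. So $I^{s}$ acts trivially on it and its slope is less than $s$, a contradiction.
\end{proof}

\subsection{Swan conductors of tensor products}
\begin{thm}[Bushnell--Henniart {\cite[Theorem AS]{BH}}]\label{BH}
Let $F$ be a non-Archimedean locally compact field. Let $\sigma,\sigma'$ be nonzero, finite dimensional, smooth semisimple complex representations of its Weil group, and write $\varsigma=\Sw/\dim$. If $\varsigma(\sigma)\le\varsigma(\chi\otimes\sigma)$ for all characters $\chi$, then
\[
\varsigma(\sigma\otimes\sigma')\ge\tfrac12\max\{\varsigma(\sigma),\varsigma(\sigma')\}.
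\]
\end{thm}

The proof in \cite{BH} uses the local Langlands correspondence and the conductor formula of \cite{BHK}, so it needs a finite residue field. We pass to our field $K$ by specialization.

\begin{prop}\label{half}
Let $\rho$ and $\sigma$ be irreducible representations of $I$, and suppose that $s=\varsigma(\rho)\notin\Z$. Then
\[
\sw(\rho,\sigma)\ge\frac{s}{2}\dim\rho\,\dim\sigma .
\]
\end{prop}
\begin{proof}
Let $\gamma\in I$ lift a topological generator of $I/P$. Some power of $\rho(\gamma)$ centralizes the finite group $\rho(P)$. It then commutes with $\rho(I)$ and is a scalar. So $\rho$ has finite projective image. A suitable tame twist of $\rho$ has determinant of finite order, and hence finite image. The same holds for $\sigma$. Tame twists do not change the assertion, so we may assume that $\rho$ and $\sigma$ are representations of a finite group $G=\mathrm{Gal}(L/K)$.

By Theorem~\ref{KG}, $G$ acts on a smooth curve $Y$ over $k$, fixing a point $y$ with local field $L$. Let $u$ be a rational function on $Y$ which is a uniformizer at $y$. The ramification filtration of $G$ is determined by the numbers
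\[
i_{G}(\gamma)=\mathrm{ord}_{y}(\gamma^{*}u-u)\qquad(\gamma\in G,\ \gamma\neq1).
\]
The curve, the action, $y$ and $u$ are defined over a finitely generated subring $R\subset k$. After localizing $R$, we may assume that the curve is smooth over $R$, that $u$ is a parameter along the section $y$, and that the leading coefficient of each $\gamma^{*}u-u\in R[[u]]$ with $\gamma\ne1$ is a unit.

Reduction modulo a maximal ideal of $R$ gives a faithful action of $G$ on $\mathbb{F}_{q}[[u]]$ with the same function $i_{G}$. Therefore $\mathbb{F}_{q}((u))$ is a totally ramified Galois extension of the local field $F=\mathbb{F}_{q}((u))^{G}$, and every representation of $G$ has the same slopes over $F$ as over $K$.

Fix an isomorphism $\Ql\cong\mathbb{C}$. A character $\chi$ of the Weil group of $F$ has integral slope, so $\varsigma(\chi\otimes\rho^{\vee})=\max\{\varsigma(\chi),s\}\ge s$. Thus Theorem~\ref{BH} applies to $\rho^{\vee}$ and $\sigma$.
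\end{proof}

\begin{rem}
In characteristic zero this inequality holds for a simple reason: at least half of the slopes of $\rho^{\vee}\otimes\sigma$ are $\ge s$ (see \cite{A}). This is false in characteristic $p$. If $P$ acts irreducibly on $\rho$, then $I^{s}$ acts by scalars, and \emph{every} slope of $\rho^{\vee}\otimes\rho$ is less than $s$. This already happens for the Airy sheaf of rank two when $p=2$.
\end{rem}

\subsection{Spectral types}
\begin{df}[spectral types]
Let $V$ be a representation of dimension $n\ge1$. For an irreducible $\rho$ and $i\ge1$, let $m_{(\rho,i)}$ be the number of indecomposable summands $\rho\otimes U_{m}$ of $V$ with $m\ge i$. Let $J(V)$ be the set of pairs $j=(\rho,i)$ with $m_{j}>0$. We call $(m_{j})_{j\in J(V)}$ the \emph{spectral type} of $V$. For $j=(\rho,i)\in J(V)$ we put
\[
\rho_{j}=\rho,\qquad\nu_{j}=\dim\rho,\qquad
e_{j}=n+\frac{\sw(\rho_{j},V)-m_{j}}{\nu_{j}} .
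\]
\end{df}

We have $\sum_{j}m_{j}\nu_{j}=n$ and $\sum_{j}m_{j}^{2}=h(V,V)$. It follows that
\begin{equation}\label{localaverage}
a(V,V)=\sum_{j\in J(V)}m_{j}\nu_{j}e_{j}.
\end{equation}
Since $m_{(\rho,i)}\le m_{(\rho,1)}=h(\rho,V)$, we also have
\begin{equation}\label{first}
e_{(\rho,i)}\ge e_{(\rho,1)}=\frac{a(\rho,V)}{\dim\rho}\ge0 .
\end{equation}
The numbers $e_{j}$ do not change when $V$ is twisted by a character.

\begin{prop}\label{key}
Let $j\in J(V)$ with $\nu_{j}\ge2$, and put
\[
c_{j}=\frac{\lceil n/2\rceil-m_{j}}{\nu_{j}}\ge0 .
\]
If $\chi$ is a character with $\varsigma(\rho_{j}\otimes\chi)\notin\Z$, then
\[
e_{j}\ge n+\min\{n,\theta(V\otimes\chi)\}+c_{j}.
\]
In particular $e_{j}\ge n+c_{j}$.
\end{prop}
\begin{proof}
The inequality $c_{j}\ge0$ follows from $m_{j}\nu_{j}\le n$. We may assume $\chi=1$. Write $\rho=\rho_{j}$, $\nu=\nu_{j}$ and $s=\varsigma(\rho)$, so that $s\in\frac1\nu\Z\setminus\Z$. For an irreducible constituent $\sigma$ of $V$ of slope $\mu$, put
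\[
b=\frac{\sw(\rho,\sigma)}{\nu\dim\sigma}.
\]
If $\mu\neq s$ then $b=\max\{s,\mu\}$. If $\mu=s$ then $b\ge s/2$ by Proposition~\ref{half}.

Suppose that $s>2$. Then $s\ge2+\frac1\nu$, and so $b\ge1+\frac1{2\nu}$.

Suppose that $s<2$. Then $\frac1\nu\le s\le2-\frac1\nu$. The difference $b-\max\{\mu-1,0\}$ is at least $\min\{s,1\}$ if $\mu\neq s$, and at least $\frac12\min\{s,2-s\}$ if $\mu=s$. In both cases it is at least $\frac1{2\nu}$.

Summing over the constituents of $V$, we obtain for either range of $s$
\[
\sw(\rho,V)\ge\nu\min\{n,\theta(V)\}+\frac n2 .
\]
The other terms are integers, so $n/2$ may be replaced by $\lceil n/2\rceil$. This is the first assertion. The second follows from it and Lemma~\ref{twist}.
\end{proof}

\section{Fourier transform and local data}
We now introduce the lattice of local data and compute the action of the Fourier and Euler transforms on it. Tate twists are omitted.

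\subsection{Local data and the index of rigidity}
A \emph{local system} is a nonzero lisse $\Ql$-sheaf on a dense open subset of $\PP_{k}$. We identify two local systems which are isomorphic on a smaller open subset. Let $I_{x}$ be the inertia group at $x\in\PP(k)=k\cup\{\infty\}$.

\begin{df}[local data]
A \emph{local datum} of rank $n\ge1$ is a family $\alpha=(V_{x})_{x\in\PP(k)}$ of isomorphism classes of $n$-dimensional representations of the groups $I_{x}$, almost all trivial. For local data $\alpha,\alpha'$ of ranks $n,n'$ we put
\[
\langle\alpha,\alpha'\rangle=2nn'-\sum_{x}a(V_{x},V'_{x}).
\]
The local monodromies of a local system $\cE$ form a local datum $[\cE]$. A local datum is \emph{realizable} if it is $[\cE]$ for an irreducible $\cE$.
\end{df}

The Grothendieck--Ogg--Shafarevich formula gives
\[
\langle[\cE],[\cG]\rangle=\chi(\PP,j_{*}\mathcal{H}om(\cE,\cG)).
\]
Here $H^{0}$ is $\Hom(\cE,\cG)$ and $H^{2}$ is dual to $\Hom(\cG,\cE)$. Therefore
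\begin{equation}\label{negative}
\langle[\cE],[\cG]\rangle\le0\quad\text{if $\cE$ and $\cG$ are irreducible and not isomorphic.}
\end{equation}
The \emph{index of rigidity} of an irreducible $\cE$ is
\[
\idx\cE=\langle[\cE],[\cE]\rangle=2-2g,\qquad 2g=\dim H^{1}(\PP,j_{*}\mathcal{E}nd\,\cE).
\]
This dimension is even because the cup product is a symplectic form. Thus $\cE$ is rigid if and only if $\idx\cE>0$. By \eqref{negative}, a rigid $\cE$ is the only irreducible local system with local datum $[\cE]$.

A local datum $(\chi_{x})$ of rank one is realizable if and only if
\begin{equation}\label{rankone}
\prod_{x}\tau(\chi_{x})=1 .
\end{equation}
Indeed, by Theorem~\ref{KG} a character of $I_{x}$ of $p$-power order extends to a local system ramified only at $x$. This reduces the claim to the tame case, which is Kummer theory.

Twists by local systems of rank one and M\"obius transformations act on local data and preserve $\langle\ ,\ \rangle$.

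\subsection{The lattice of local data}
The Fourier transform of a local system can be supported at a point, so we enlarge the set of local data.

\begin{df}[the lattice $\Lambda$]
Let $\Lambda^{+}$ be the monoid, under direct sum, of isomorphism classes of tuples
\[
X=\bigl((\Phi_{x})_{x\in k};V\bigr),
\]
where $\Phi_{x}$ is a representation of $I_{x}$, zero for almost all $x$, and $V$ is a representation of $I_{\infty}$. It generates a free abelian group $\Lambda$. We put $\rank X=\dim V$. We denote by $\delta_{x}$ the tuple in which $\Phi_{x}$ is the trivial character and all other entries are zero.
\end{df}

We regard a local datum as an element of $\Lambda^{+}$ by putting $\Phi_{x}=V_{x}/V_{x}^{I_{x}}$ and $V=V_{\infty}$. One recovers $V_{x}$ from $\Phi_{x}$ by enlarging each block $U_{m}$ to $U_{m+1}$ and then adding trivial summands until the dimension is $n$. An irreducible perverse sheaf $M$ on $\A$ is either the middle extension of an irreducible local system $\cE$ or the skyscraper sheaf at a point $x$. We put $[M]=[\cE]$ or $[M]=\delta_{x}$ accordingly.

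Let $X,X'\in\Lambda^{+}$ have ranks $n,n'$. Write $f_{x}=n-\dim\Phi_{x}$ and $f'_{x}=n'-\dim\Phi'_{x}$, and put
\[
s_{x}=\sw(\Phi_{x},\Phi'_{x})+f_{x}\Sw\Phi'_{x}+f'_{x}\Sw\Phi_{x}.
\]
Define
\begin{equation}\label{form}
\langle X,X'\rangle=2nn'-a(V,V')-\sum_{x\in k}\bigl(nn'+s_{x}-f_{x}f'_{x}-h(\Phi_{x},\Phi'_{x})\bigr).
\end{equation}
For local data we have $\sw(V_{x},V'_{x})=s_{x}$ and $h(V_{x},V'_{x})=f_{x}f'_{x}+h(\Phi_{x},\Phi'_{x})$. So \eqref{form} extends the previous pairing to a symmetric bilinear form on $\Lambda$. It gives
\[
\langle X,\delta_{x}\rangle=\dim\Phi_{x}+h(\Phi_{x},1)-n .
\]
Since $h(\Phi_{x},1)$ is the number of blocks $U_{m}$ in $\Phi_{x}$, we obtain the following.

\begin{lem}\label{datum}
A nonzero $X\in\Lambda^{+}$ is a local datum if and only if $\langle X,\delta_{x}\rangle\le0$ for all $x\in k$.
\end{lem}

\subsection{Fourier transform}
Fix a nontrivial character $\psi$ of $\mathbb{F}_{p}$. The Fourier transform $\FT$ with kernel $\cL_{\psi}(ty)$ is an autoequivalence of $D^{b}_{c}(\A,\Ql)$. It permutes the irreducible perverse sheaves and satisfies $\FT^{2}=[-1]^{*}$ (see \cite{L}). It exchanges the skyscraper sheaves with the sheaves $\cL_{\psi}(yt)$, $y\in k$, up to shift.

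Every representation $V$ of $I_{\infty}$ decomposes uniquely as
\[
V=\Theta\oplus\bigoplus_{y\in k}\Psi_{y}\otimes\cL_{\psi}(-yt),
\]
where $\Theta$ has slopes $>1$ and each $\Psi_{y}$ has slopes $<1$ (see \cite[8.5.7]{K2}). So an element of $\Lambda^{+}$ is the same as a triple $((\Phi_{x}),(\Psi_{y}),\Theta)$. We identify $I_{x}$ with $I_{0}$ by translation.

\begin{thm}[Laumon {\cite[2.3.3.1, 2.4.3]{L}}; see also {\cite[\S\S7.4, 7.5]{K3}}]\label{Laumon}
There are equivalences of categories
\[
\begin{array}{ll}
F^{0,\infty}\colon\mathrm{Rep}(I_{0})\to\mathrm{Rep}(I_{\infty})^{<1},&\dim F^{0,\infty}\Phi=\dim\Phi+\Sw\Phi,\\[2pt]
F^{\infty,0}\colon\mathrm{Rep}(I_{\infty})^{<1}\to\mathrm{Rep}(I_{0}),&\dim F^{\infty,0}\Psi=\dim\Psi-\Sw\Psi,\\[2pt]
F^{\infty,\infty}\colon\mathrm{Rep}(I_{\infty})^{>1}\to\mathrm{Rep}(I_{\infty})^{>1},&\dim F^{\infty,\infty}\Theta=\Sw\Theta-\dim\Theta,
\end{array}
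\]
where the superscripts $<1$ and $>1$ refer to the slopes. They preserve Swan conductors. For $X\in\Lambda^{+}$ define $\FT X$ by
\[
\hat\Phi_{y}=F^{\infty,0}\Psi_{y},\qquad\hat\Psi_{-x}=F^{0,\infty}\Phi_{x},\qquad\hat\Theta=F^{\infty,\infty}\Theta .
\]
Then $\FT^{2}X=[-1]^{*}X$, and $[\FT M]=\FT[M]$ for every irreducible perverse sheaf $M$.
\end{thm}

In particular, for a local datum $\alpha=(V_{x})$ we have
\begin{equation}\label{rankFT}
\rank\FT\alpha=\sum_{x\in k}a(V_{x})+\theta(V_{\infty}).
\end{equation}

Katz shows in \cite[\S3.0]{K4} that $\FT$ preserves the index of rigidity. We need this also for data which are not known to be realizable.

\begin{prop}\label{isometry}
We have $\langle\FT X,\FT X'\rangle=\langle X,X'\rangle$ for all $X,X'\in\Lambda^{+}$.
\end{prop}
\begin{proof}
First let $X=[M]$ and $X'=[M']$ with $M,M'$ irreducible perverse sheaves. The complex $R\Hom(M,M')$ is dual to $R\Gamma_{c}(\A,M\otimes DM')$. The stalk of $M\otimes DM'$ at $x$ has Euler characteristic $f_{x}f'_{x}$. So the Grothendieck--Ogg--Shafarevich formula gives
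\[
\chi\bigl(R\Hom(M,M')\bigr)=nn'-\sw(V,V')-\sum_{x\in k}(nn'+s_{x}-f_{x}f'_{x}).
\]
Comparing with \eqref{form}, we find
\[
\langle X,X'\rangle=\chi\bigl(R\Hom(M,M')\bigr)+\sum_{x}h(\Phi_{x},\Phi'_{x})+\sum_{y}h(\Psi_{y},\Psi'_{y})+h(\Theta,\Theta').
\]
The right side is invariant, because the global and local Fourier transforms are equivalences. This proves the proposition for such $X,X'$.

For general $X$ put $u=\sum_{y}\dim\Psi_{y}$, $v=\dim\Theta$, $w=\sum_{x}\dt\Phi_{x}$ and $\theta=\theta(V)$, and similarly for $X'$. Put
\begin{align*}
B_{0}(\Phi,\Phi')&=\dt\Phi\,\dt\Phi'-\Sw\Phi\,\Sw\Phi'-\sw(\Phi,\Phi')+h(\Phi,\Phi'),\\
B(W,W')&=\dim W\dim W'-\sw(W,W')+h(W,W').
\end{align*}
We have $n=u+v$ and
\begin{multline*}
\sw(V,V')=\sum_{y}\sw(\Psi_{y},\Psi'_{y})+\sum_{y\neq y'}\dim\Psi_{y}\dim\Psi'_{y'}\\
+u(v'+\theta')+u'(v+\theta)+\sw(\Theta,\Theta').
\end{multline*}
Substituting this in \eqref{form} gives
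\begin{multline*}
\langle X,X'\rangle=\sum_{x}B_{0}(\Phi_{x},\Phi'_{x})+\sum_{y}B(\Psi_{y},\Psi'_{y})+B(\Theta,\Theta')\\
-(uw'+u'w)-(vw'+v'w)-(u\theta'+u'\theta).
\end{multline*}
The Fourier transform exchanges $u$ with $w$ and $v$ with $\theta$, so it preserves the last line. Hence
\begin{multline}\label{error}
\langle\FT X,\FT X'\rangle-\langle X,X'\rangle\\
=\sum_{x}\varepsilon_{0}(\Phi_{x},\Phi'_{x})-\sum_{y}\varepsilon_{0}(\hat\Phi_{y},\hat\Phi'_{y})+\varepsilon_{\infty}(\Theta,\Theta'),
\end{multline}
where
\begin{align*}
\varepsilon_{0}(\Phi,\Phi')&=B(F^{0,\infty}\Phi,F^{0,\infty}\Phi')-B_{0}(\Phi,\Phi'),\\
\varepsilon_{\infty}(\Theta,\Theta')&=B(\hat\Theta,\hat\Theta')-B(\Theta,\Theta').
\end{align*}
The terms $h$ cancel in $\varepsilon_{0}$ and $\varepsilon_{\infty}$. So these functions are additive in exact sequences in each variable, and $\varepsilon_{0}$ vanishes on pairs of tame representations. It remains to show that both vanish on irreducible pairs.

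For an irreducible $\Phi$, Theorem~\ref{KG} gives an irreducible perverse sheaf with $\Phi_{0}=\Phi$, with $\Phi_{x}=0$ for $x\neq0$, and with $V$ tame. (If $\Phi$ is trivial, take the skyscraper sheaf.) For two such sheaves the left side of \eqref{error} is zero and the right side is $\varepsilon_{0}(\Phi,\Phi')$. Thus $\varepsilon_{0}=0$. In the same way, extending irreducible $\Theta,\Theta'$ from $\infty$ to $\mathbb{G}_{m}$ shows that $\varepsilon_{\infty}=0$.
\end{proof}

\subsection{Twisted Euler transform}
Let $\alpha=(V_{x})$ be a local datum of rank $n$. In notation modelled on \cite{H}, we consider the set of choices
\[
\mathcal{J}(\alpha)=\prod_{x\in\PP(k)}J(V_{x}).
\]
It is finite, since for trivial $V_{x}$ the set $J(V_{x})$ has one element $j$, for which $e_{j}=0$. For $\jj=(j_{x})\in\mathcal{J}(\alpha)$ put
\[
d(\alpha;\jj)=\sum_{x}e_{j_{x}}-2n,\qquad\omega(\jj)=\prod_{x}\frac{m_{j_{x}}\nu_{j_{x}}}{n}.
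\]
The weights $\omega(\jj)$ are positive and have sum $1$. By \eqref{localaverage},
\begin{equation}\label{average}
\langle\alpha,\alpha\rangle=-n\sum_{\jj\in\mathcal{J}(\alpha)}\omega(\jj)\,d(\alpha;\jj).
\end{equation}
We call $\jj$ \emph{leading} if every $j_{x}$ has the form $(\rho,1)$. By \eqref{first}, the minimum of $d(\alpha;\jj)$ is attained at a leading choice.

The first of the next two propositions is the analogue of the rank formulas of \cite{K4}, \cite{A} and \cite{H}.

\begin{prop}\label{Euler}
Suppose that $\jj$ is leading and that all $\chi_{x}=\rho_{j_{x}}$ are characters. Put $\lambda=\prod_{x}\tau(\chi_{x})$. Let $\cL$ be the local system of rank one with monodromy $\chi_{x}$ at each $x\in k$ and $\chi_{\infty}\lambda^{-1}$ at $\infty$.
\begin{enumerate}
\item If $\lambda=1$, then $\langle\alpha,[\cL]\rangle=-d(\alpha;\jj)$.
\item Suppose that $\lambda\neq1$ and that $\FT(\alpha\otimes\cL^{-1})$ is a local datum. Let $\cK$ be the Kummer sheaf on $\mathbb{G}_{m}$ whose monodromy at $0$ is the inverse of $F^{\infty,0}\lambda$. Then the \emph{twisted Euler transform}
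\[
E(\jj)\alpha=\FT\bigl(\cK\otimes\FT(\alpha\otimes\cL^{-1})\bigr)
\]
has rank $n+d(\alpha;\jj)$.
\end{enumerate}
\end{prop}
\begin{proof}
The sheaf $\cL$ exists by \eqref{rankone}. We have $e_{j_{x}}=a(\chi_{x},V_{x})$, which proves 1.

For 2, let $\Psi_{y},\Theta,u,v,w,\theta$ refer to $\alpha\otimes\cL^{-1}$, with the notation of the previous proof. Then $w=\sum_{x\in k}e_{j_{x}}$, and the local datum $(\hat V_{y})=\FT(\alpha\otimes\cL^{-1})$ has rank $w+\theta$. The functor $F^{\infty,0}$ fixes the trivial character, so $\lambda'=F^{\infty,0}\lambda$ is a nontrivial tame character. Therefore
\[
h(\lambda',\hat V_{0})=h(\lambda',\hat\Phi_{0})=h(\lambda,\Psi_{0})=h(\chi_{\infty},V_{\infty})=m_{j_{\infty}}.
\]
We apply \eqref{rankFT} to $\cK\otimes(\hat V_{y})$. The point $0$ contributes $\Sw\Psi_{0}+w+\theta-m_{j_{\infty}}$. A finite point $y\neq0$ contributes $\dt\hat\Phi_{y}=\dim\Psi_{y}$. The point $\infty$ contributes $v$. Since
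\[
\Sw\Psi_{0}+\sum_{y\neq0}\dim\Psi_{y}+v+\theta=\sw(\chi_{\infty},V_{\infty}),
\]
the total is
\[
w+\sw(\chi_{\infty},V_{\infty})-m_{j_{\infty}}=w+e_{j_{\infty}}-n=n+d(\alpha;\jj).\qedhere
\]
\end{proof}

\begin{prop}\label{Fourier}
Let $\jj\in\mathcal{J}(\alpha)$, and suppose that $\nu_{j_{\infty}}\ge2$ and $d(\alpha;\jj)<c_{j_{\infty}}$. Then $\rho_{j_{x}}$ is a character for every $x\in k$. Moreover there is a local system $\cL$ of rank one, with monodromy $\rho_{j_{x}}$ at each $x\in k$, such that
\[
\rank\FT(\alpha\otimes\cL^{-1})<n .
\]
\end{prop}
\begin{proof}
If $\nu_{j_{x}}\ge2$ for some $x\in k$, Proposition~\ref{key} gives $e_{j_{x}}\ge n$ and $e_{j_{\infty}}\ge n+c_{j_{\infty}}$. This contradicts the hypothesis.

By Lemma~\ref{twist}, choose a character $\chi$ of $I_{\infty}$ with $\varsigma(\rho_{j_{\infty}}\otimes\chi^{-1})\notin\Z$. Multiplying $\chi$ by a tame character does not affect this property. So by \eqref{rankone} we may assume that $\chi$ and the $\rho_{j_{x}}$, $x\in k$, are the monodromies of some $\cL$. Put
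\[
\theta=\theta(V_{\infty}\otimes\chi^{-1}),\qquad\hat n=\rank\FT(\alpha\otimes\cL^{-1}).
\]
By \eqref{rankFT} and \eqref{first}, $\hat n\le\sum_{x\in k}e_{j_{x}}+\theta$. Proposition~\ref{key} now gives
\[
d(\alpha;\jj)\ge\sum_{x\in k}e_{j_{x}}+\min\{n,\theta\}-n+c_{j_{\infty}}\ge\min\{n,\hat n\}-n+c_{j_{\infty}}.
\]
Since $d(\alpha;\jj)<c_{j_{\infty}}$, we must have $\hat n<n$.
\end{proof}

\section{Reduction of the rank and real roots}
We now combine Propositions~\ref{Euler} and \ref{Fourier} with the identity \eqref{average}.

\subsection{Real roots and minimal elements}
We call two irreducible local systems \emph{equivalent} if they are joined by a chain of rank one twists, M\"obius transformations and Fourier transforms, in which all terms are local systems. By Proposition~\ref{isometry}, equivalent local systems have the same index of rigidity.

\begin{df}[real roots]
The set $\Dre\subset\Lambda^{+}$ of \emph{real roots} consists of the elements $\delta_{x}$, $x\in k$, and the classes $[\cG]$ of the irreducible local systems equivalent to one of rank one. We put
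\[
\cN=\{X\in\Lambda^{+}\setminus\{0\}\mid\langle X,\beta\rangle\le0\text{ for all }\beta\in\Dre\}.
\]
\end{df}

\begin{lem}\label{N}
\begin{enumerate}
\item Every element of $\cN$ is a local datum of rank at least $2$.
\item The set $\cN$ is stable under rank one twists, M\"obius transformations and $\FT$.
\item If $\cE$ is irreducible and not rigid, then $[\cE]\in\cN$.
\end{enumerate}
\end{lem}
\begin{proof}
Elements of $\cN$ are local data by Lemma~\ref{datum}. Let $\alpha$ be a local datum of rank one. By \eqref{rankone} there is an $\cL$ whose monodromies agree with $\alpha$, except possibly for a tame factor at $\infty$. Then $\langle\alpha,[\cL]\rangle\ge1$, so $\alpha\notin\cN$. This proves 1.

The isometry $\FT$ permutes $\Dre$. Twists and M\"obius transformations permute the real roots of positive rank and send local data to local data. So 2 follows from Lemma~\ref{datum}.

A local system equivalent to one of rank one is rigid. So 3 follows from \eqref{negative} and Lemma~\ref{datum}.
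\end{proof}

\begin{df}[minimal elements]
An element of $\cN$ is \emph{minimal} if it has the smallest rank in its orbit under the operations of Lemma~\ref{N}.
\end{df}

\begin{prop}\label{minimal}
Let $\alpha\in\cN$ be minimal. Then $d(\alpha;\jj)\ge0$ for all $\jj\in\mathcal{J}(\alpha)$. If $\nu_{j_{z}}\ge2$ at a point $z$, then $d(\alpha;\jj)\ge c_{j_{z}}$. Consequently $\langle X,X\rangle\le0$ for every $X\in\cN$.
\end{prop}
\begin{proof}
If $\nu_{j_{z}}\ge2$, we move $z$ to $\infty$. Proposition~\ref{Fourier} and minimality then give $d(\alpha;\jj)\ge c_{j_{z}}\ge0$.

Suppose that all $\rho_{j_{x}}$ are characters. By \eqref{first} we may assume that $\jj$ is leading, and we apply Proposition~\ref{Euler}. If $\lambda=1$, then $d(\alpha;\jj)=-\langle\alpha,[\cL]\rangle\ge0$. If $\lambda\neq1$, then by Lemma~\ref{N} the element $E(\jj)\alpha$ is defined and lies in the orbit of $\alpha$. Its rank is $\rank\alpha+d(\alpha;\jj)$, so again $d(\alpha;\jj)\ge0$.

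The last assertion follows from \eqref{average}, since every orbit contains a minimal element.
\end{proof}

\subsection{Katz's algorithm}
Let $\alpha$ be a local datum of rank $n\ge2$ with $\langle\alpha,\alpha\rangle>0$. By \eqref{average} there is a leading $\jj$ with $d(\alpha;\jj)<0$. Exactly one of the following cases occurs for this $\jj$.
\begin{itemize}
\item[(a)] Some $\rho_{j_{z}}$ has dimension at least $2$. We move $z$ to $\infty$ and form $\FT(\alpha\otimes\cL^{-1})$ as in Proposition~\ref{Fourier}.
\item[(b)] All $\rho_{j_{x}}$ are characters and $\lambda\neq1$. We form $E(\jj)\alpha$ as in Proposition~\ref{Euler}.
\item[(c)] All $\rho_{j_{x}}$ are characters and $\lambda=1$.
\end{itemize}
We say that this \emph{reduction step succeeds} if we are in case (a) or (b) and each Fourier transform involved is a local datum. Its result is then a local datum of rank less than $n$, with the same value of $\langle\alpha,\alpha\rangle$.

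\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\cE$ be an irreducible $\Ql$-local system of rank $n$ on a dense open subset of $\PP_{k}$, where $\ell\neq p$. Then $\cE$ is rigid if and only if it can be transformed into a local system of rank one by rank one twists, M\"obius transformations and Fourier transforms.

More precisely, if $\cE$ is rigid and $n\ge2$, then every reduction step for $[\cE]$ succeeds and yields a rigid irreducible local system of smaller rank.
\end{thm}
\begin{proof}
Local systems of rank one are rigid, and equivalence preserves rigidity. So it is enough to prove the last assertion.

In case (c), Proposition~\ref{Euler} gives $\langle[\cE],[\cL]\rangle>0$. This contradicts \eqref{negative}, as $n\ge2$. Thus we are in case (a) or (b).

The Fourier transform of an irreducible local system is an irreducible local system, unless the former is some $\cL_{\psi}(yt)$. Since $n\ge2$, this exception does not occur in (a), nor in the first transform of (b). If it occurred in the second transform of (b), we would have
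\[
\FT(\cE\otimes\cL^{-1})\cong\cK^{-1}\otimes\cL_{\psi}(yt)
\]
for some $y$. By \eqref{rankFT} the Fourier transform of the right side has rank one, so that $n=1$. Hence the step succeeds. Its result is equivalent to $\cE$, and it has smaller rank by Propositions~\ref{Euler} and \ref{Fourier}.
\end{proof}

For local systems with a single singular point the description can be made more precise.

\begin{cor}
Let $\cE$ be a rigid local system which is lisse on $\A$ and has irreducible monodromy at $\infty$. Then there are lisse sheaves $\cL_{0},\ldots,\cL_{r}$ of rank one on $\A$ such that
\[
\cE\cong\cL_{r}\otimes\FT\bigl(\cL_{r-1}\otimes\cdots\otimes\FT(\cL_{1}\otimes\FT\cL_{0})\cdots\bigr).
\]
\end{cor}
\begin{proof}
Suppose that $\rank\cE\ge2$. The set $\mathcal{J}([\cE])$ has one element. We are in case (a) with $z=\infty$, and $\cL$ is lisse on $\A$. The Fourier transform of $\cE\otimes\cL^{-1}$ has positive rank. So by \eqref{rankFT} the monodromy of $\cE\otimes\cL^{-1}$ at $\infty$ has slope $>1$. By Theorem~\ref{Laumon}, $\FT(\cE\otimes\cL^{-1})$ is again lisse on $\A$ with irreducible monodromy at $\infty$. We conclude by induction on the rank, using $\FT^{-1}=\FT\circ[-1]^{*}$.
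\end{proof}

We next turn to existence. Condition 3 below extends the test given in \cite[\S6.4]{K4} and \cite{A}. Condition 2 is modelled on the criteria for roots in \cite{C} and for $(-2)$-curves in \cite{R}.

\begin{thm}\label{existence}
For a local datum $\alpha$ with $\langle\alpha,\alpha\rangle>0$ the following are equivalent.
\begin{enumerate}
\item The datum $\alpha$ is realizable.
\item We have $\langle\alpha,\beta\rangle\le0$ for every real root $\beta\neq\alpha$.
\item Starting from $\alpha$, the reduction steps succeed until the rank is one, and the final datum satisfies \eqref{rankone}.
\end{enumerate}
Condition 3 involves fewer than $\rank\alpha$ steps and does not depend on the choices made. If these conditions hold, then $\langle\alpha,\alpha\rangle=2$, and the irreducible local system realizing $\alpha$ is unique.
\end{thm}
\begin{proof}
Condition 1 implies 2 by \eqref{negative} and Lemma~\ref{datum}. It implies 3, for all choices, by Theorem~\ref{main}.

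Assume 2. If $\alpha\notin\Dre$ then $\alpha\in\cN$, which contradicts Proposition~\ref{minimal}. So $\alpha$ is a real root of positive rank, and it is realizable.

Assume 3 for some choices. Realize the final datum and apply the inverse operations to it. By Theorem~\ref{Laumon}, at each stage we obtain an irreducible perverse sheaf whose class is the corresponding local datum. This class has positive rank, so the sheaf comes from a local system. Hence 1 holds.

The last sentence of the theorem follows from the formula for $\idx$ and from \eqref{negative}.
\end{proof}

\subsection{Non-rigid local systems}
Proposition~\ref{minimal} also limits the rank of a minimal element. The proof below replaces each singular point by a chain of partitions, as is done for unramified differential equations in \cite{O} and \cite{HO}.

\begin{thm}\label{nonrigid}
Let $\cE$ be an irreducible local system with $\idx\cE=2-2g\le0$. Let $n$ be the smallest rank of a local system equivalent to $\cE$.
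\begin{enumerate}
\item If $g\ge2$, then $n\le6g$. If moreover $n>4g-2$, then $\cE$ is equivalent to a tame local system of rank $n$ with three singular points.
\item If $g=1$, then $\cE$ is equivalent to a local system of rank $n$ of one of the following kinds.
\begin{itemize}
\item[(i)] Its local datum is $(W_{x}^{\oplus n/2})_{x}$, where $\dim W_{x}=2$ for all $x$ and $\sum_{x}a(W_{x},W_{x})=8$.
\item[(ii)] It is tame with three singular points, and their spectral types are partitions of $n$ into $q_{1},q_{2},q_{3}$ equal parts. Here $(q_{1},q_{2},q_{3})$ is $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
\end{itemize}
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{N} we may assume that $\alpha=[\cE]=(V_{x})$ is a minimal element of $\cN$.

\medskip\noindent
\emph{Step 1: constituents of dimension at least two.}
Suppose that some $j\in J(V_{z})$ has $\nu_{j}\ge2$ and $m_{j}<n/2$. The choices $\jj$ with $j_{z}=j$ have total weight $m_{j}\nu_{j}/n$. So \eqref{average} and Proposition~\ref{minimal} give
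\[
2g-2\ge m_{j}\bigl(\lceil n/2\rceil-m_{j}\bigr)\ge\lceil n/2\rceil-1>0 .
\]
Then $g\ge2$ and $n\le4g-2$, as required. Hence we may assume that each point $x$ is of one of two kinds. At a point of the \emph{first kind}, all constituents of $V_{x}$ are characters. At a point of the \emph{second kind}, $V_{x}=\rho^{\oplus n/2}$ with $\rho$ irreducible of dimension $2$.

\medskip\noindent
\emph{Step 2: levels.}
Let $x$ be of the first kind. For each integer $q\ge0$ we define a partition of $J(V_{x})$, called the level $q$. At level $0$ the classes are single elements. At a level $q\ge1$, two elements $j,j'$ are in the same class if $\sw(\rho_{j},\rho_{j'})<q$. Let $m_{j}^{(q)}$ be the \emph{size} of the class of $j$, that is, the sum of the $m_{j'}$ over this class. Then
\[
e_{j}=\sum_{q\ge0}\bigl(n-m_{j}^{(q)}\bigr),\qquad
\theta(V_{x}\otimes\rho_{j}^{-1})=\sum_{q\ge2}\bigl(n-m_{j}^{(q)}\bigr).
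\]
The levels with more than one class are $q=0,\ldots,r_{x}-1$ for some $r_{x}\ge0$, and from now on we count only these. If $r_{x}\le1$, then $V_{x}$ is a twist of a tame representation by a character.

Let $x$ be of the second kind, and let $j$ be the only element of $J(V_{x})$. Then $e_{j}=n\,a(\rho,\rho)/4$ by \eqref{localaverage}. The number $a(\rho,\rho)$ is even. To see this, extend $\rho$ by Theorem~\ref{KG}. The extension has even index of rigidity, and its tame monodromy $W$ has $a(W,W)\in\{0,2\}$. Thus $e_{j}=r_{x}n/2$ with $r_{x}=a(\rho,\rho)/2\in\Z$, and $r_{x}\ge2$ by Proposition~\ref{key}. We attach to $x$ a collection of $r_{x}$ levels, each of size $n/2$.

If $z$ is of the first kind, then every $\jj$ satisfies
\begin{equation}\label{star}
\sum_{x\neq z}e_{j_{x}}+\sum_{q\ge2}\bigl(n-m_{j_{z}}^{(q)}\bigr)\ge n .
\end{equation}
This is clear if there is a point of the second kind. Otherwise move $z$ to $\infty$, and take $\cL$ with monodromy $\rho_{j_{x}}$ at each $x\neq z$ and a tame twist of $\rho_{j_{z}}$ at $z$. By \eqref{rankFT} and \eqref{first}, the left side of \eqref{star} is at least $\rank\FT(\alpha\otimes\cL^{-1})$. This is at least $n$ by minimality.

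Now fix a choice $\jj$ which minimizes $e_{j_{x}}$ at every point. By \eqref{average},
\[
2g-2=n\,d(\alpha;\jj)+\sum_{x}D_{x},\qquad
D_{x}=\sum_{j\in J(V_{x})}m_{j}\nu_{j}(e_{j}-e_{j_{x}})\ge0 .
\]
The number $d(\alpha;\jj)$ is a nonnegative integer. If it is positive, then $n\le2g-2$ and we are done. So assume $d(\alpha;\jj)=0$. Put $R=\sum_{x}r_{x}$. The $R$ sizes belonging to $\jj$ satisfy
\begin{equation}\label{sizes}
\sum(n-\text{size})=2n .
\end{equation}
Each term is less than $n$, so $R\ge3$.

\medskip\noindent
\emph{Step 3: the case $R\ge4$.}
By \eqref{sizes}, either some size exceeds $n/2$, or $R=4$ and all sizes equal $n/2$.

Suppose that a size at $z$ exceeds $n/2$. Then $z$ is of the first kind. Put $r=r_{z}$. The class of $j_{z}$ at level $r-1$ has size $n-c$ with $1\le c<n/2$. Every $j$ outside this class has $e_{j}\ge r(n-c)$. On the other hand, \eqref{sizes} and \eqref{star} give
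\[
e_{j_{z}}\le
\begin{cases}
c&\text{if }r=1,\\
n&\text{if }r=2,\\
n+c&\text{if }r=3,\\
2n&\text{if }r\ge4 .
\end{cases}
\]
In each case $e_{j}-e_{j_{z}}\ge n-2c$. Hence $D_{z}\ge c(n-2c)\ge(n-1)/2$. It follows that $g\ge2$ and $n\le4g-3$.

Suppose that $R=4$ and all sizes equal $n/2$. Let $x$ be of the first kind with $r_{x}\ge1$. Then $j_{x}$ forms a class by itself at each of the $r_{x}$ levels. If $J(V_{x})$ has more than two elements, then $e_{j}>e_{j_{x}}$ for every $j\neq j_{x}$, so $D_{x}\ge n/2$. In that case $g\ge2$ and $n\le4g-4$. If this happens at no point, then all $D_{x}$ vanish and $g=1$. Each $V_{x}$ is then $W_{x}^{\oplus n/2}$ with $\dim W_{x}=2$, and we are in case (i).

\medskip\noindent
\emph{Step 4: the case $R=3$.}
A point of the second kind is excluded by \eqref{sizes}. A point of the first kind with $r_{z}\ge2$ is excluded by \eqref{star}, whose left side would be a single term less than $n$. So, after a twist, $\cE$ is tame with three singular points. Their spectral types are three partitions of $n$. The largest parts $b_{1}\ge b_{2}\ge b_{3}$ of these partitions satisfy $b_{1}+b_{2}+b_{3}=n$, and
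\[
2g-2=D_{1}+D_{2}+D_{3},\qquad D_{i}=\sum_{c}c(b_{i}-c),
\]
where $c$ runs over the parts of the $i$-th partition.

Call a partition uniform if all its parts are equal. If all three are uniform, then $g=1$ and we are in case (ii). Otherwise $g\ge2$, and it remains to find $i$ with $D_{i}\ge n/3-2$.

Each part smaller than $b_{i}$ contributes at least $b_{i}-1$ to $D_{i}$. So we are done if a non-uniform partition has $b_{i}\ge n/3$. Since $b_{1}\ge n/3$, we may assume that the first partition is uniform. Then $b_{1}$ is $n/3$ or $n/2$. If $b_{1}=n/3$, all $b_{i}$ equal $n/3$ and we are done. So let $b_{1}=n/2$, whence $n/4\le b_{2}<n/2$.

If the second partition is uniform, then $b_{3}$ is $n/6$ or $n/4$, and so divides $n$. The third partition therefore has at least two parts smaller than $b_{3}$, and $D_{3}\ge2(b_{3}-1)\ge n/3-2$.

If the second partition has at least two parts smaller than $b_{2}$, then $D_{2}\ge2(b_{2}-1)\ge n/2-2$.

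Finally suppose that it has exactly one such part $c$, and that $b_{2}<n/3$. Then $n=3b_{2}+c$. Since $n$ is even, $f=b_{2}-c$ is even, so $f\ge2$. We obtain
\[
3D_{2}-(n-6)=3cf-3f-4c+6=(c-1)(3f-4)+2>0 .\qedhere
\]
\end{proof}

\begin{rem}
In case (i) we have $a(W_{x},W_{x})=2r_{x}$ and $\sum_{x}r_{x}=4$, and $W_{x}$ can be irreducible only if $r_{x}\ge2$. This leaves ten possible types. They match the ten families of rank two connections attached to the Painlev\'e equations in \cite{PS}. Thus no further numerical type appears in small characteristic, not even for $p=2$, where $W_{x}$ may be primitive.
\end{rem}

\end{document}
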